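\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Val}{Val}
\DeclareMathOperator{\QM}{QM}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\dv}{div}
\newcommand{\IA}{\mathbb A}
\newcommand{\IG}{\mathbb G}
\newcommand{\IN}{\mathbb N}
\newcommand{\IQ}{\mathbb Q}
\newcommand{\IR}{\mathbb R}
\newcommand{\IT}{\mathbb T}
\newcommand{\IZ}{\mathbb Z}
\newcommand{\hT}{\widehat{\mathbb T}}
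\newcommand{\CF}{\mathcal F}
\newcommand{\CG}{\mathcal G}
\newcommand{\CJ}{\mathcal J}
\newcommand{\CO}{\mathcal O}
\newcommand{\CR}{\mathcal R}
\newcommand{\CV}{\mathcal V}
\newcommand{\CX}{\mathcal X}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fq}{\mathfrak q}
\newcommand{\BH}{\mathbf H}
\newcommand{\D}{\Delta}
\newcommand{\lam}{\lambda}
\newcommand{\vep}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\title[Stable degenerations without complements]{Stable Degenerations of log Fano Fibration Germs without Complements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of the stable degeneration theorem for log Fano fibration germs, due to Han, Miao, Qi, Wang and Zhang. The main tool is the summation formula for multiplier ideals. It shows that minimizing sequences for the $\BH$-invariant converge, that the minimizer has a finitely generated graded ring, and that two K-semistable degenerations have a common one. The proof uses no complements, no ACC theorem, and no earlier theorem on higher rank finite generation or stable degeneration.
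\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

The ground field $\Bbbk$ is algebraically closed and has characteristic zero.

\section{Introduction}

An object of Fano type should degenerate in a preferred way to a K-semistable one, and the degeneration should be found by minimizing a functional on valuations. For log Fano pairs the functional is the $\BH$-invariant, and this was carried out in \cite{HL24,BLXZ23} using \cite{LXZ22}. For klt singularities it is the normalized volume \cite{Li18}, and the theorem is the sum of \cite{Blu18,LX18,LX20,Xu20,LWX21,XZ21,XZ25}.

Sun and Zhang proposed a common generalization \cite[Conjecture 6.4]{SZ24}. A \emph{log Fano fibration germ} $(X,\D)\to Z\ni o$ consists of a klt pair, a projective contraction onto a normal affine variety over which $L=-(K_X+\D)$ is ample, and a closed point $o\in Z$. Let $n=\dim X$, choose $l_0$ with $l_0L$ very ample over $Z$, and put $R=\bigoplus_{m\in l_0\IN}R_m$ with $R_m=H^0(X,mL)$. For a filtration $\CF$ of $R$, let $I^{(t)}_\bullet$ be the sequence of base ideals of the $\CF^{mt}R_m$, and set
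\begin{gather*}
\mu(\CF)=\sup\{t\mid \lct(X,\D;I^{(t)}_\bullet)\ge1\},\qquad
\vol(\CF;t)=\limsup_{m\to\infty}\frac{\dim R_m/\CF^{mt}R_m}{m^n/n!},\\
V(\CF)=\int_\IR e^{-t}\vol(\CF;t)\,dt,\qquad \BH(\CF)=\mu(\CF)+\log V(\CF).
\end{gather*}
Let $\BH(X,\D)=\inf_\CF\BH(\CF)$. Let $\Val^*_{X,o}$ be the set of valuations of finite log discrepancy centered over $o$; each of them defines a filtration. The conjecture was proved by Han, Miao, Qi, Wang and Zhang in the following form.

\begin{thm}[{\cite[Theorem 1.1]{HMQWZ}}]\label{main}
For every log Fano fibration germ $(X,\D)\to Z\ni o$:
\begin{enumerate}
\item {\rm(Existence).} $\BH(X,\D)=\BH(v_0)$ for a quasi-monomial $v_0\in\Val^*_{X,o}$.
\item {\rm(Uniqueness).} No other valuation in $\Val^*_{X,o}$ attains $\BH(X,\D)$.
\item {\rm(Finite generation).} $\Gr_{v_0}R$ is a $\Bbbk$-algebra of finite type.
\item {\rm(Semistable degeneration).} $v_0$ induces a special degeneration to a K-semistable polarized log Fano fibration germ $(X_0,\D_0,\xi_0)\to Z_0\ni o$.
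\item {\rm(Polystable degeneration).} Up to isomorphism, this polarized germ has exactly one K-polystable special degeneration $(X_p,\D_p,\xi_0)\to Z_p\ni o$.
\end{enumerate}
\end{thm}

The proof in \cite{HMQWZ} is the only one known to us. It uses the boundedness of complements, the ACC for log canonical thresholds, the quasi-monomiality theorem of \cite{Xu20}, deformation invariance of volumes, and the finite generation theorem of \cite{XZ25}. The proof below needs none of these, and it quotes no result of \cite{HMQWZ}. The minimal model program enters once, through \cite{BCHM}. The cases $Z=\{o\}$ and $X=Z$ are not assumed, so they are reproved as well.

\medskip
\noindent{\bf Outline of the proof}

{\it Sums of valuations}. Given valuations $u_1,\dots,u_r$ on $R$, let $\CF$ be the smallest filtration dominating $\sum u_i$. For each homogeneous $s\in R$ we find a valuation $w\ge\CF$ with
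\[
w(s)+A(w)\le\CF(s)+\textstyle\sum A(u_i),
\]
where $A$ is the log discrepancy (Proposition \ref{sum}). The case $s=1$ is essentially \cite[Theorem 3.11]{XZ21}, and the idea of using the summation formula comes from there. Allowing arbitrary $s$ gives a way to prove that $\CF$ is itself a valuation.

{\it Existence and uniqueness}. We make the convexity argument of \cite{BLXZ23} quantitative. Minimizing sequences are then Cauchy in a uniform metric, which gives existence and uniqueness together.

{\it Finite generation}. The first variation at the minimizer $u$ bounds $w-u$ by $A(w)-A(u)$ for all $w\ge u$. A zero estimate deduces from this that $u$ is quasi-monomial. A second use of the first variation shows that $u$ is determined by finitely many inequalities. We then write $u=\sum a_iE_i$ on a log resolution and apply Proposition \ref{sum} to the $a_i\ord_{E_i}$. The inequalities force $w=u$, so $\CF=u$, and $\CF$ is finitely generated by \cite{BCHM}. Comparing $u$ with this $\CF$ is the strategy of \cite{Xu21}. It was carried out by multi-step degenerations in \cite{XZ25} and by Koszul complexes in \cite{Che25}; see also \cite{Liu26}.

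{\it Two-step degeneration}. We follow the scheme of \cite{LWX21,HL24}, as does \cite{HMQWZ}. Its main step, the construction of a common degeneration, becomes one more application of Proposition \ref{sum}.

\medskip
Section \ref{s2} lists the quoted results and proves Proposition \ref{sum}. Section \ref{s3} gives criteria for a valuation to be quasi-monomial and special. Section \ref{s4} contains the dimension counts. The minimizer is studied in Section \ref{s5}, and its degenerations in Section \ref{s6}.

\section{Preliminaries}\label{s2}

\subsection{Notation and quoted results}
The letters $c$ and $M$ denote small and large positive constants, which may change from line to line. Besides equivariant resolution, Kawamata--Viehweg vanishing and inversion of adjunction \cite{KM98}, we use the following facts about klt pairs and graded rings.

\begin{enumerate}
\item[(Q1)] \emph{Log discrepancies} \cite[\S\S3--6]{JM12}, \cite[Chapter 1]{Xu25}. The function $A$ is lower semicontinuous for pointwise convergence, and $\lct(\fa_\bullet)=\inf_w A(w)/w(\fa_\bullet)$. For a log resolution $(Y,E)$, $A$ is linear on the cones of $\QM(Y,E)$. The retraction to $\QM(Y,E)$ preserves values on components of $E$, and strictly decreases $A$ outside $\QM(Y,E)$. A valuation is quasi-monomial if and only if its rational rank and residual transcendence degree add up to the dimension. On a regular scheme, a valuation with $A<\infty$ extends to the completion at its center, with the same $A$. The Gauss extension to new variables of weights $c_i\ge0$ increases $A$ by $\sum c_i$.

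\item[(Q2)] \emph{Izumi's inequality} \cite[Theorem 3.1]{Li18}. At a klt point $x$ we have $\lct_x(g)\ge 1/(M\ord_xg)$ for all $g$. Equivalently, $w\le MA(w)\ord_x$ whenever the center of $w$ contains $x$.

\item[(Q3)] \emph{Multiplier ideals} \cite[\S\S9.3--9.5]{Laz04}. Let $\fc$ be a product of ideals with nonnegative real exponents. Elements $g\in\CJ(\fc)$ satisfy $w(g)+A(w)\ge w(\fc)$ for all $w$. Conversely, $g\in\CJ(\fc)$ if strict inequality holds for all divisors on a log resolution. In a product with a smooth variety, the multiplier ideal of the restriction of $\fc$ to a fiber is contained in the restriction of $\CJ(\fc)$.

\item[(Q4)] \emph{Hilbert functions} \cite[\S\S1--2]{KK12}. Let $B$ be a graded subalgebra of a finitely generated $\IN$-graded domain of dimension at most $n+1$ with degree zero part $\Bbbk$. If $B_m\ne0$ for $m\gg0$, then $\dim B_m/m^n$ converges. If a semigroup $\Gamma\subset\IN^n\times\IZ_{>0}$ generates $\IZ^{n+1}$ and $\#\Gamma_m=O(m^n)$, then $\#\Gamma_m/m^n$ converges to the volume of its Okounkov body. This limit is therefore the supremum of the limits for finitely generated subsemigroups.

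\item[(Q5)] \emph{Finite generation} \cite[Corollaries 1.4.3 and 1.3.2]{BCHM}. If $E_1,\dots,E_r$ are prime divisors of log discrepancy less than $1$ over an affine klt pair $(U,\D_U)$, then the $\CO(U)$-algebra $\bigoplus_{\nu\in\IN^r}\{g\in\CO(U)\mid\ord_{E_i}g\ge\nu_i\ \forall i\}$ is finitely generated.
\end{enumerate}
Gr\"obner fans and Bia\l ynicki-Birula cells are recalled where they are used.

\subsection{Relative cone construction}
Let $C=\Spec R$, and let $x\in C$ be the point with ideal $\fm_x=\fm_o\oplus R_{>0}$. Let $\pi:\widetilde C\to X$ be the total space of $-l_0L$, with zero section $X'$. The pair $(\widetilde C,\pi^*\D+(1-1/l_0)X')$ is klt and its log canonical class is $\IQ$-linearly trivial. So it descends crepantly along the birational contraction $\widetilde C\to C$ to a klt pair $(C,\D_C)$.

The $\IG_m$-invariant valuations on $C$ are the functions $u=v+b\deg$, meaning $u(s)=v(s)+bm$ on $R_m$, with $v$ centered on $X$ and $b\ge0$. Computing on $\widetilde C$ gives
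\[
A(u):=A_{C,\D_C}(u)=A_{X,\D}(v)+b.
\]
Let $\CV$ be the set of those with $v\in\Val_{X,o}^*$ and $b>0$; equivalently, $u$ has center $x$ and $A(u)<\infty$.

We fix a torus $\IT$, possibly trivial, acting on the germ. Then $\hT=\IT\times\IG_m$ acts on $R$. \emph{Homogeneous} elements are nonzero $\hT$-eigenvectors, and \emph{invariant} means $\hT$-invariant. An invariant valuation of $g$ is the minimum over the homogeneous components of $g$. We compare functions on $R$ by their values on homogeneous elements, taking $\IT$ trivial if they are not invariant.

Since $0\le w(g)\le A(w)/\lct(g)$, Tychonoff's theorem and (Q1) show that the invariant valuations on $C$ with $A\le a$ form a compact set. We refer to this as \emph{compactness}.

\subsection{Filtrations}
A \emph{filtration} is a decreasing, left continuous, multiplicative family of $R_0$-submodules $\CF^\lam R_m$ whose order function $\CF(s)=\max\{\lam\mid s\in\CF^\lam R_m\}$ is linearly bounded:
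\[
c\ord_{\fm_o}(s)-Mm\le\CF(s)\le M(\ord_{\fm_o}(s)+m).
\]
The \emph{shift} $\CF+b\deg$ has slope $\mu(\CF)+b$ and integral $e^{-b}V(\CF)$, so $\BH$ is unchanged by shifts. After a shift, $\CF$ is \emph{positive}, which means $c\ord_x\le\CF\le M\ord_x$. Members of $\CV$ are positive filtrations by (Q2), and any two positive filtrations bound each other up to constant factors. The next lemma goes back to \cite[\S4]{XZ20}.

\begin{lem}\label{slope}
We have $\mu(u)\le A(u)$ for $u\in\CV$. For every positive filtration $\CF$ there is $u\in\CV$ with $u\ge\CF$ and $A(u)\le\mu(\CF)$.
\end{lem}

\begin{proof}
For $u=v+b\deg$ and $t>A(u)$ we have $v(I_\bullet^{(t)})\ge t-b>A(v)$. This proves the first claim, and shows that $\mu(\CF)$ is finite.

Fix $t>t'>\mu(\CF)$. By compactness it suffices to find $u\ge\CF$ with $A(u)\le t$. It is enough to check $u\ge\CF$ in positive degrees: for $s\in R_0$, apply this to $s^ks_0$ with $s_0\in R_{l_0}$ and let $k\to\infty$.

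If $\CF^{mt}R_m=0$ for all $m>0$, take $u=t\deg$. Otherwise use (Q1) to choose $v$ with $A(v)<\psi(t')$, where $\psi(\tau)=v(I_\bullet^{(\tau)})$. The function $\psi$ is convex, finite for $\tau\le t$, and zero for $\tau\le0$. So it has a supporting line of positive slope at $t'$, and we rescale $v$ to make the slope $1$. For $s\in R_m$ we get
\[
v(s)/m\ge\psi(\CF(s)/m)\ge\psi(t')+\CF(s)/m-t'.
\]
Take $u=v+(t'-\psi(t'))\deg$.
\end{proof}

\subsection{Sums of valuations}
The summation formula below is due to Takagi \cite{Tak06}, refining \cite{Mus02}. We include the proof by local vanishing (cf.\ \cite{JM08}) to cover the boundary $\D_C$.

\begin{lem}\label{takagi}
For nonzero $g_1,\dots,g_N\in R$ and $\theta>0$,
\[
\CJ\big((g_1,\dots,g_N)^\theta\big)=\sum_{\theta_1+\dots+\theta_N=\theta}\CJ\big(g_1^{\theta_1}\cdots g_N^{\theta_N}\big).
\]
\end{lem}

\begin{proof}
By induction it suffices to show $\CJ((\fa+\fb)^\theta\fc)=\sum_{0<\tau<\theta}\CJ(\fa^\tau\fb^{\theta-\tau}\fc)$. On a common log resolution $Y$, the ideals $\fa+\fb$, $\fa$, $\fb$ define divisors $G$, $G+G'$, $G+G''$, with $G'$ and $G''$ effective and disjoint. Write the left side as $H^0(Y,\lceil B\rceil)$ in the usual way. The summands on the right are $H^0(Y,D_\tau)$, where $D_\tau=\lceil B-\tau G'-(\theta-\tau)G''\rceil$.

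Choose $\tau_1<\dots<\tau_k$ cutting $(0,\theta)$ into open intervals on which $D_\tau$ takes constant values $D^0,\dots,D^k$. Away from $G''$ we have $\lceil B\rceil=D^0\ge\dots\ge D^k$ and $D_{\tau_i}=D^i$. Away from $G'$ we have $D^0\le\dots\le D^k=\lceil B\rceil$ and $D_{\tau_i}=D^{i-1}$. So the sequence
\[
0\to\bigoplus_{i=1}^k\CO_Y(D_{\tau_i})\to\bigoplus_{i=0}^k\CO_Y(D^i)\to\CO_Y(\lceil B\rceil)\to0,
\]
given by differences and the sum, is exact. Kawamata--Viehweg vanishing gives $H^1(Y,D_{\tau_i})=0$, so the last map is surjective on sections.
\end{proof}

Let $u_1,\dots,u_r$ be nontrivial invariant valuations on $C$ with $A(u_i)<\infty$, whose centers contain $x$. Define $\CF=u_1\boxplus\dots\boxplus u_r$ by letting $\CF^\lam$ be the span of the homogeneous $g$ with $\sum u_i(g)\ge\lam$. By (Q2), $\CF\le M\ord_x$.

\begin{prop}\label{sum}
For every homogeneous $s$ there is an invariant valuation $w\ge\CF$ with
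\[
w(s)+A(w)\le\CF(s)+\textstyle\sum_iA(u_i).
\]
\end{prop}

\begin{proof}
Put $\phi=\sum u_i$ and $a=\sum A(u_i)$. Let $p$ be a positive integer and $\lam=\CF(s)+a+1/p$. Choose homogeneous generators $g_j$ of the ideal $\CF^p$ with $\phi(g_j)\ge p$. If $\sum\theta_j=\lam/p$, then $\CJ(\prod g_j^{\theta_j})$ is a homogeneous ideal. Adding the inequalities (Q3) for the $u_i$ shows that its elements satisfy $\phi+a\ge\lam$. By Lemma \ref{takagi},
\[
\CJ\big((\CF^p)^{\lam/p}\big)\subset\CF^{\lam-a}\not\ni s .
\]
Hence an equivariant log resolution provides an invariant valuation $w_p$ with $w_p(\CF^p)=p$ and $w_p(s)+A(w_p)\le\lam$. Let $w$ be a cluster point of the $w_p$. It satisfies the required inequality. If $g$ is homogeneous and $\phi(g)>0$, then $g^{\lceil p/\phi(g)\rceil}\in\CF^p$ for all $p$, so $w(g)\ge\phi(g)$. Thus $w\ge\CF$.
\end{proof}

\section{Special valuations}\label{s3}

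\subsection{Degenerations induced by valuations}
This subsection adapts standard constructions \cite{BHJ17,LX18,LX20} to germs. Let $u\in\CV$ be invariant, with $\Gr_uR$ finitely generated. Put $X_u=\Proj\Gr_uR$ and $Z_u=\Spec\Gr_uR_0$. Define $\D_u$ by replacing each component of $\D$ with the divisorial part of the scheme cut out by its initial ideal. We call $u$ \emph{special} if $(X_u,\D_u)$ is klt.

A real cocharacter of $\hT$ that is positive on all weights of $\fm_x$ grades $R$, and so defines a member of $\CV$. We call it a \emph{Reeb vector}, and use the same letter for the vector and the valuation. Reeb vectors form an open convex cone. The grading of $\Gr_uR$ by values of $u$ is a Reeb vector $\xi_u$ for a torus acting on $X_u$.

Choose homogeneous algebra generators $g_1,\dots,g_N\in\fm_x$ of $R$, with ideal of relations $I$. For $a\in\IR^N_{>0}$ let $u_a$ be the filtration whose $\lam$-th step is spanned by the monomials $g^\nu$ with $\la a,\nu\ra\ge\lam$. Its graded ring is defined by the ideal $\ini_aI$ of lowest weight forms, and $u_a$ is a valuation when this ideal is prime. If the initial forms of the $g_j$ generate $\Gr_uR$, then $u=u_a$ for $a=(u(g_j))_j$. Indeed, subtracting monomials raises $u$ indefinitely, and $u\le Mu_a$.

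The Gr\"obner fan \cite[Chapters 1--2]{Stu96}, applied after homogenizing, divides $\IR_{>0}^N$ into finitely many relatively open rational cones. On each, the initial ideals of $I$ and of the components of $\D$ are constant. Moreover $\ini_{a+\vep a'}=\ini_{a'}\ini_a$ on these ideals for $0<\vep\ll1$.

\begin{lem}\label{rees}
Let $u_1,\dots,u_k\in\CV$ be $\IZ$-valued, and assume that
\[
\CR=\bigoplus_{\lam\in\IZ^k}\{s\in R\mid u_i(s)\ge\lam_i\ \forall i\}\,t^{-\lam}
\]
is finitely generated. Put $\CX=\Proj\CR$ and $H=\{t_1\cdots t_k=0\}$, and let $\D_\CX$ be the closure of $\D\times\IG_m^k$. Then $\CX$ is normal and $-(K_\CX+\D_\CX+H)\sim_\IQ\CO(1)$. For $w\in\CV$ with $w\ge\sum u_i$, the Gauss extension $\tilde w$ with $\tilde w(t_i)=1$ has a center on $\CX$, and
\[
A_{\CX,\D_\CX+H}(\tilde w)=A(w)-b-\textstyle\sum A(u_i),
\]
where $b\ge0$ is the largest number with $w-b\deg\ge\sum u_i$.
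\end{lem}

\begin{proof}
The ring $\CR$ is cut out of $R[t^{\pm1}]$ by $k$ valuations, so it is normal. The $i$-th one is the Gauss extension of $u_i$ with $t_j\mapsto\delta_{ij}$, and it is the order along the prime divisor $\{t_i=0\}$. For $s\in R_m$ with $m>0$ divisible, view $s^{-1}$ as a rational $m$-canonical form on $X$, and put
\[
\Omega_s=\prod_i t_i^{u_i(s)-mA(u_i)}\cdot s^{-1}\wedge\Big(\frac{dt_1}{t_1}\wedge\dots\wedge\frac{dt_k}{t_k}\Big)^{\otimes m}.
\]
With respect to $-\frac1m\dv\Omega_s$, the Gauss extension of $w$ with weights $c_i$ has log discrepancy
\[
A(w)-w(s)/m+\textstyle\sum_i c_i\big(u_i(s)/m-A(u_i)\big).
\]
This is zero for the components of $H$. So $\dv\Omega_s=-m(\D_\CX+H)$ on the chart where $s\prod t_i^{-u_i(s)}\neq0$. These charts cover $\CX$, which gives the first claim. The valuation $\tilde w$ is nonnegative on $\CR_0$, so it has a center. On a chart containing the center, $w(s)-\sum u_i(s)=mb$.
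\end{proof}

\begin{cor}\label{tc}
Let $u\in\CV$ be invariant and $\IZ$-valued, with $\Gr_uR$ finitely generated.
\begin{enumerate}
\item If $A(w)>A(u)$ for all invariant $w\in\CV$ with $w\ge u$ and $w\ne u$, then $u$ is special.
\item If $u$ is special, then $\mu(u)=A(u)$, and $(X_u,\D_u)\to Z_u\ni o$ is a log Fano fibration germ. After replacing $l_0$ by a multiple, its anticanonical ring is $\Gr_uR$.
\end{enumerate}
\end{cor}

\begin{proof}
Since $u=u_a$, Lemma \ref{rees} applies with $k=1$ and $H=X_u$. By adjunction and its inversion, $u$ is special if and only if $(\CX,\D_\CX+H)$ is plt. Every invariant divisorial valuation centered in $H$ is a multiple of some $\tilde w$ with $w\ge u$ and $b=0$. This gives (1).

If the pair is plt, then $A(w)\ge A(u)$ for all $w\ge u$, so $\mu(u)=A(u)$ by Lemma \ref{slope}. For divisible $m\ge0$, the sections of $\CO_\CX(m)$ are the elements of $R_m[t^{\pm1}]$ regular along $H$, that is, $\CR_m$. They surject onto the sections on $H$ by Kawamata--Viehweg vanishing.
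\end{proof}

In case (2), $\CX$ is a special test configuration of the germ. Conversely, every special test configuration arises in this way, from the order along its central fiber. Product configurations correspond to Reeb vectors. From now on we replace $l_0$ by a multiple whenever we pass to a degeneration.

\begin{lem}\label{perturb}
The function $A$ is linear on the Reeb vectors of a torus. Let $u$ be invariant and special.
\begin{enumerate}
\item $u$ is quasi-monomial and $A(u)=A(\xi_u)$. There are $\IQ$-valued invariant special valuations $u'$ with the same degeneration as $u$ and with $\xi_{u'}\to\xi_u$.
\item Let $w$ be a special valuation on $X_u$, invariant under $\IT$ and the torus of $\xi_u$. For $0<\vep\ll1$ there is an invariant special $u_\vep\in\CV$ with degeneration $(X_u)_w$ such that
\[
\xi_{u_\vep}=\xi_u+\vep\xi_w,\qquad A(u_\vep)=A(u)+\vep A(w).
\]
\end{enumerate}
\end{lem}

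\begin{proof}
Write $u=u_a$, and let $a'$ vary in the Gr\"obner cone of $a$. All $u_{a'}$ have the same degeneration, and rational $a'$ are dense. Choose $n+1$ of the $g_j$ with algebraically independent initial forms. They define a generically finite map $C\to\IA^{n+1}$, under which $u_{a'}$ restricts to a monomial valuation. So $u_{a'}$ is quasi-monomial, and
\begin{equation}\label{ram}
A(u_{a'})=\textstyle\sum a'_j-u_{a'}(K_{C/\IA^{n+1}}+\D_C),
\end{equation}
the sum being over the chosen indices. This is continuous in $a'$.

The span of the cone defines a torus acting on $X_u$. It acts on anticanonical sections in two ways, through the grading of $\Gr_uR$ and naturally, and the two differ by a character. For integral $a'$, the residue of $\Omega_s$ is the inverse of the initial form of $s$. So this initial form has natural weight $u_{a'}(s)-mA(u_{a'})$. Thus $A(u_{a'})$ is the value at $a'$ of a linear form determined by the character. The same computation applies to the Reeb vector $a'$ on $X_u$ itself. By continuity we get (1) and the linearity of $A$.

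For (2), enlarge the set of $g_j$ so that their iterated initial forms generate $\Gr_w\Gr_uR$. Put $a'_j=w(\ini_ug_j)$ and $u_\vep=u_{a+\vep a'}$. This has the stated degeneration and Reeb vector; the boundaries agree because flat limits commute with taking cycles. By (1), $A(u_\vep)$ is affine in $\vep$ with slope $A(w)$. Its limit at $0$ is $A(u)$, because \eqref{ram} also holds at $\vep=0$.
\end{proof}

\subsection{A criterion for quasi-monomiality}
The next proof is a zero estimate in the spirit of Skoda and Waldschmidt. On regular schemes, Bao, Guan, Mi, Sun, Yuan and Zhou \cite{BGMSYZ} prove the stronger statement that every valuation computing an asymptotic jumping number is quasi-monomial. They also conclude by counting, but start from Skoda's $L^2$ division theorem.

\begin{thm}\label{qm}
Let $u\in\CV$ be invariant. Suppose there is $M$ such that
\begin{equation}\label{sharp}
w(g)-u(g)\le M\,u(g)\big(A(w)-A(u)\big)
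\end{equation}
for all homogeneous $g$ and all invariant $w\in\CV$ with $w\ge u$. Then $u$ is quasi-monomial.
\end{thm}

\begin{proof}
Let $d$ be the sum of the rational rank and the residual transcendence degree of $u$. For a value $\lam>0$ of $u$ on $R$, let $N=\dim\Gr_u^{\le\lam}R$. By (Q2), $N\ge c\lam^{n+1}$. We show that $N=O(\lam^d)$, which forces $d=n+1$. So let $k$ be an integer with $k^d<N$; we must prove $k=O(\lam)$.

\emph{Step 1: a klt pair.} Put $\fa_p=\{u\ge p\}$. Fix a small $\vep_0<u(\fm_x)$ independent of $\lam$, and put $\vep=\vep_0/\lam$. We claim that if $g$ is homogeneous, $u(g)\le\lam$, and $0<\theta<A(u)-\vep u(g)$, then
\begin{equation}\label{klt}
\CJ(g^\vep\fa_p^{\theta/p})\not\subset\fm_x\quad\text{for some }p.
\end{equation}
By (Q2), we may take $\vep_0$ so small that $\vep w(g)\le A(w)/2$ whenever the center of $w$ contains $x$. If \eqref{klt} fails, there are therefore invariant $w_p$ with $w_p(\fa_p)=p$ and $A(w_p)/2\le A(w_p)-\vep w_p(g)\le\theta$. As in Proposition \ref{sum}, a cluster point $w$ satisfies $w\ge u$ and $A(w)-\vep w(g)\le\theta$. This contradicts \eqref{sharp} once $\vep_0M\le1$.

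\emph{Step 2: a valuation near the diagonal.} Let $f_1,\dots,f_N$ be homogeneous elements whose initial forms are a basis of $\Gr^{\le\lam}_uR$. The group generated by the $u(f_j)$ has a basis $\gamma_1,\dots,\gamma_r>0$ such that
\[
u(f_j)=\la\gamma,\alpha_j\ra,\qquad\lam-u(f_j)=\la\gamma,\beta_j\ra,\qquad\alpha_j,\beta_j\in\IN^r.
\]
(Take a regular subdivision of the cone dual to these $2N$ elements.) Choose $z_i\in\Bbbk(C)$ with $u(z_i)=\gamma_i$, and a resolution $Y\to C$ on which the $z_i$ and $f_j/z^{\alpha_j}$ are regular at the center of $u$. Let $\widehat\CO$ be the completed local ring there, with a coefficient field $\kappa\supset\Bbbk$. Let $e_j\in\kappa$ be the residue of $f_j/z^{\alpha_j}$. Define the $\kappa$-algebra map $\iota:\kappa[t_1,\dots,t_r]\to\widehat\CO$ by $t_i\mapsto z_i$. Then $u(f_j-\iota(e_jt^{\alpha_j}))>u(f_j)$.

Let $t_{r+1},\dots,t_{d'}$ be a transcendence basis of $\kappa/\Bbbk$, so $d'\le d$, and put $\gamma_i=0$ for $i>r$. Let $\partial_1,\dots,\partial_{d'}$ be the derivations of $\kappa[t]$ dual to the $t_i$. Taylor expansion,
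\[
f\otimes b\longmapsto f\sum_\nu\iota(\partial^\nu b)\,y^\nu/\nu!,
\]
identifies $\widehat\CO[[y_1,\dots,y_{d'}]]$ with a completed local ring of $Y\times_\Bbbk\IA^r_\kappa$. For $\sigma>0$, let $u_\sigma$ be the Gauss extension of $u$ with $u_\sigma(y_i)=\gamma_i+\sigma$, viewed on $R\otimes_\Bbbk\kappa[t]$. It restricts to $u$ on $R$, and to the monomial valuation of weights $\gamma$ on $\kappa[t]$. By (Q1),
\[
A(u_\sigma)=A(u)+\textstyle\sum\gamma_i+d'\sigma .
\]

\emph{Step 3: an auxiliary function.} Consider the equations
\[
\textstyle\sum_jb_jt^{\beta_j}\,\partial^\nu(e_jt^{\alpha_j})=0\qquad(|\nu|<k)
\]
in unknowns $b_j\in\kappa$. As $\alpha_j+\beta_j$ does not depend on $j$, each is a single $\kappa$-linear equation. There are at most $k^d<N$ of them, so there is a nonzero solution. By the Leibniz rule it also satisfies $\sum_je_jt^{\alpha_j}\partial^\nu(b_jt^{\beta_j})=0$ for $|\nu|<k$. Put $\Phi=\sum_jf_j\otimes b_jt^{\beta_j}$. The coefficient of $y^\nu$ in $\Phi$ has value at least $\lam-\la\gamma,\nu\ra$, with strict inequality for $|\nu|<k$. So we can fix a small $\sigma>0$ with
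\[
u_\sigma(\Phi)\ge\lam+k\sigma.
\]

\emph{Step 4: degenerating $\Phi$.} A general one-parameter subgroup of $\hT\times\IG_m^r$ degenerates $\Phi$ to one of its eigencomponents $\Phi_0=g\,t^\beta$. Here $g$ is a nonzero $\kappa$-linear combination of some $f_j$, all of the same weight and of value $\lam-\la\gamma,\beta\ra$. Put $\beta'=\lfloor\vep\beta\rfloor$ and $q=\la\gamma,\beta'\ra$. Since $q\le\vep_0<u(\fm_x)$, the ideal
\[
\fq=\{u_\sigma>q\}=\fm_x+(t^\nu\mid\la\gamma,\nu\ra>q)\subset R\otimes\kappa[t]
\]
is torus invariant. Take any numbers
\[
0<\theta<A(u)-\vep(\lam-\la\gamma,\beta\ra),\qquad0<\rho_i<1+\beta'_i-\vep\beta_i .
\]
Specialize the coefficients of $g$ to general values in $\Bbbk$. Step 1 applies to the result, so \eqref{klt} holds for $g$ itself by (Q3). For $\fc=\fa_p^{\theta/p}\prod_{i\le r} t_i^{\rho_i}$ we get
\[
\CJ(\Phi_0^\vep\fc)\supset\CJ(g^\vep\fa_p^{\theta/p})\,t^{\beta'}\not\subset\fq .
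\]
It follows that $\CJ(\Phi^\vep\fc)\not\subset\fq$. Otherwise, since $\fc$ and $\fq$ are invariant, the multiplier ideal of the degeneration over $\IA^1_\tau$ would lie in $\fq[\tau^{\pm1}]$, hence in $\fq[\tau]$, contradicting (Q3) at $\tau=0$.

So some element of $\CJ(\Phi^\vep\fc)$ has $u_\sigma\le q$, and (Q3) gives
\[
q+A(u)+\textstyle\sum\gamma_i+d'\sigma\ \ge\ \vep(\lam+k\sigma)+\theta+\la\gamma,\rho\ra .
\]
Let $\theta$ and the $\rho_i$ tend to their upper bounds. Everything cancels except $d'\sigma\ge\vep k\sigma$. Thus $k\le d\lam/\vep_0$.
\end{proof}

\subsection{A criterion for finite generation}

\begin{defi}
Let $P$ be a finite set of homogeneous generators of $\fm_x$. An invariant $u\in\CV$ is \emph{$P$-rigid} if it is the only invariant $w\in\CV$ with $w\ge u$ on $P$ and $A(w)\le A(u)$.
\end{defi}

\begin{thm}\label{fg}
If $u$ is $P$-rigid, then $\Gr_uR$ is finitely generated and $u$ is special.
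\end{thm}

\begin{proof}
Let $(Y,E)$ be an equivariant log resolution of $\D_C$ and the divisors of all $g\in P$. By (Q1) and rigidity, $u$ equals its retraction to $\QM(Y,E)$. So $u$ is monomial, with weights $a_i>0$ along components $E_1,\dots,E_r$ of $E$. Put $\phi=\sum a_i\ord_{E_i}$. Then
\[
u\ge\phi,\qquad u=\phi\text{ on }P,\qquad A(u)=\textstyle\sum a_iA(E_i).
\]

\emph{Step 1: $u$ is a sum of divisorial valuations.} Let $\CF=a_1\ord_{E_1}\boxplus\dots\boxplus a_r\ord_{E_r}$, so $\CF\le u$. Given a homogeneous $s$, Proposition \ref{sum} yields $w\ge\CF$ with $w(s)+A(w)\le\CF(s)+A(u)$. Then $A(w)\le A(u)$, and $w\ge\phi=u$ on $P$. Hence $w=u$, and so $u(s)\le\CF(s)$. Thus $u=\CF$.

\emph{Step 2: finite generation.} By rigidity and scaling, $A(w)\ge A(u)\min_{g\in P}w(g)/u(g)$ for all invariant $w$. For large $p$ let $\fb=(g^{\lfloor p/u(g)\rfloor}\mid g\in P)$. Then $\CJ(\fb^{\theta/p})=R$ for $\theta<A(u)$. By Lemma \ref{takagi} there is a divisor
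\[
B=\textstyle\sum_{g\in P}\theta_g\lfloor p/u(g)\rfloor\dv(g),\qquad\sum\theta_g=\theta/p,
\]
such that $(C,\D_C+B)$ is klt at $x$. We have $\sum a_iA_{C,\D_C+B}(E_i)=A(u)-u(B)$. The terms on the left are positive, and the right side tends to $0$ as $\theta\to A(u)$ and $p\to\infty$. So (Q5) applies near $x$.

With $\fa_\nu=\{g\mid\ord_{E_i}g\ge\nu_i\ \forall i\}$, the $\Bbbk$-algebra $\bigoplus_\nu\fa_\nu/\fm_x\fa_\nu$ is therefore generated by the classes of finitely many homogeneous $g_j\in\fm_x$. By Step 1 it surjects onto $\Gr_uR$. So the initial forms of the $g_j$ generate $\Gr_uR$. We may assume that the $g_j$ also generate $R$.

\emph{Step 3: the degeneration is klt.} Consider the $u'$ in the open cone of $\QM(Y,E)$ containing $u$ that are $P$-rigid and for which $(u'(g_j))_j$ lies in the Gr\"obner cone of $(u(g_j))_j$. By (Q1), rigidity can be tested on $w\in\QM(Y,E)$, where $A$ and the values on $P$ are rational and linear on each cone. The functions $u'(g_j)$ are rational and piecewise linear. Eliminating $w$ by Fourier--Motzkin, we see that our set is a finite union of sets defined by rational linear equations and strict inequalities.

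The set contains $u$, so it contains a rational point $u'$. By Step 1 for $u'$, the initial forms of the same $g_j$ generate $\Gr_{u'}R$. Hence $u'$ and $u$ have the same degeneration. It is klt by Corollary \ref{tc}(1), applied to a multiple of $u'$.
\end{proof}

\section{Asymptotic invariants}\label{s4}

\subsection{Counting sections}
Fix a finite-dimensional $\IT$-stable subspace $W\subset R_{l_0}$ that is base point free and defines a birational map. Its powers $W^j\subset R_{jl_0}$ have dimension at least $cj^n$.

\begin{lem}\label{W}
There is $M\ge l_0$ such that $u(s)\le MjA(u)$ for all $0\ne s\in W^j$ and all $u=v+b\deg$ with $b\ge0$.
\end{lem}

\begin{proof}
Take a log resolution $Y$ of $(X,\D)$ and a smooth projective compactification to which the map defined by $W$ extends. The pullback of $\{s=0\}$ extends to an effective divisor of degree $O(j)$, so its multiplicities are $O(j)$. Thus $v(s)\le MjA_Y(v)$. Since $(X,\D)$ is klt, $A_Y\le MA_{X,\D}$.
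\end{proof}

\begin{lem}\label{limit}
For a positive filtration $\CF$ and $t\ge0$ we have $\dim R_m/\CF^{mt}R_m\le Mm^n(1+t)^n$. Moreover $\vol(\CF;t)$ is a limit for all but countably many $t$.
\end{lem}

\begin{proof}
For the bound we may assume $\CF=u\in\CV$ and $t\ge1$. Fix $0\neq s_0\in R_{l_0}$. Multiplication by $s_0^j$, for $0\le j\le mt$, embeds $\Gr_u^{<mt}R_m$ into $\Gr_u^{<Mmt}R$, with images in distinct degrees. The latter space has dimension $O((mt)^{n+1})$.

Fix $T$. For $t\le T$, the quotient $R_m/\CF^{mt}R_m$ is spanned by monomials of length $O(m)$ in homogeneous generators of $\fm_x$. These lie in the algebra $B$ generated by the monomials of positive degree and suitably bounded length. So the quotient has dimension $\dim B_m-\dim(B_m\cap\CF^{mt}R_m)$. For all $t$ but at most one, the intersections are either all zero or all nonzero for $m\gg0$. Now apply (Q4).
\end{proof}

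\begin{lem}\label{fujita}
Let $u\in\CV$ be invariant and quasi-monomial, $T\gg0$ and $\vep>0$. There is a finite set $P\subset\fm_x$ of homogeneous elements such that, for $m\gg0$, the initial forms of monomials in $P$ span a subspace of codimension at most $\vep m^n$ in $\Gr_u^{\le Tm}R_m$.
\end{lem}

\begin{proof}
Write $u=v+b\deg$, with $v$ monomial of weights $\alpha\in\IR^n_{\ge0}$ in coordinates at a closed point of a model of $X$. Order exponents by $\alpha$ and then lexicographically, and let $\nu(s)\in\IN^n$ be the least exponent in $s$. The semigroup $\Gamma=\{(\nu(s),m)\mid s\in R_m,\ u(s)\le Tm\}$ satisfies $\#\Gamma_m=\dim\Gr_u^{\le Tm}R_m$. It generates $\IZ^n\times l_0\IZ$ for $T\gg0$, since every rational function is a ratio of sections. Approximate $\Gamma$ by a finitely generated subsemigroup using (Q4). Lift its generators to $R$, and take their homogeneous components lying in $\fm_x$.
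\end{proof}

\subsection{Weighted averages}
A \emph{basis compatible with} a positive filtration $\CF$ is a sequence $(s_i)$ in $R_m$ whose initial forms are a basis of $\Gr_\CF R_m$. By Lemma \ref{limit} and dominated convergence,
\[
V(\CF)=\lim_{m\to\infty}\frac{n!}{m^n}\sum_ie^{-\CF(s_i)/m}.
\]
This is positive by Lemma \ref{W}, and is unchanged if $l_0$ is replaced by a multiple.

Two positive filtrations $\CF,\CG$ have a common compatible basis, homogeneous if they are invariant: lift bases of the bigraded pieces (cf.\ \cite{AZ22,XZ21}). It is also compatible with $\min(\CF,\CG)$, and with the filtration $(\CF\boxplus\CG)^\lam=\sum_{\lam'}\CF^{\lam'}\cap\CG^{\lam-\lam'}$, which takes the value $\CF(s_i)+\CG(s_i)$ on $s_i$. For valuations this is the sum defined earlier.

For $u\in\CV$ and bases compatible with $u$ and $\CF$, put
\[
p_i=\frac{e^{-u(s_i)/m}}{\sum_je^{-u(s_j)/m}},\qquad S(u;\CF)=\lim_{m\to\infty}\sum_ip_i\frac{\CF(s_i)}m .
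\]
Note that $p_i\ge cm^{-n}$ when $u(s_i)\le Mm$. By Lemma \ref{limit}, the second moments $\sum p_i(\CF(s_i)/m)^2$ are bounded. Taylor's formula at level $m$ therefore shows that the limit exists, and that
\begin{equation}\label{taylor}
\log V(u\boxplus t\CF)=\log V(u)-tS(u;\CF)+O(t^2)\qquad(t\downarrow0).
\end{equation}
For $\CF=u$ the left side is $\log V((1+t)u)$, and both signs of $t$ are allowed. Jensen's inequality gives
\begin{equation}\label{jensen}
\log V(\CF)\ge\log V(u)-S(u;\CF)+S(u;u).
\end{equation}
Among bases compatible with $u$, the sum $\sum p_i\CF(s_i)$ is largest for those also compatible with $\CF$, as one sees on each $\Gr^\lam_uR_m$. In particular $S(u;\cdot)$ is monotone. We write
\[
D_u(w)=A(w)-S(u;w).
\]

\subsection{Separating valuations}
The next lemma is a uniform version of the argument of \cite[Proposition 2.7]{LX20} and \cite[Lemma 3.16]{BLXZ23}.

\begin{lem}\label{sep}
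For $a,\delta>0$ there is $c>0$ with the following property. Let $u,w\in\CV$ with $u\ge\deg$, $A(u)\le a$ and $w\not\le(1+\delta)u$. Then for infinitely many $m$, a basis compatible with $u$ and $w$ has at least $cm^n$ members with
\[
u(s_i)\le m/c,\qquad w(s_i)\ge u(s_i)+cm.
\]
\end{lem}

\begin{proof}
Choose $s$ with $w(s)>(1+\delta)\lam$, where $\lam=u(s)$. Then $\lam>0$ and $\deg s\le\lam$. For $k\gg0$ put $j=\lfloor\delta k\lam/(2Ma)\rfloor$ and $m=k\deg s+jl_0$, with $M$ from Lemma \ref{W}. The ratios of $j$, $m$ and $k\lam$ are bounded in terms of $a$ and $\delta$. Nonzero elements of $s^kW^j\subset R_m$ satisfy $u\le(1+\delta/2)k\lam$ and $w\ge(1+\delta)k\lam$. So at least $\dim W^j$ members of the basis satisfy both inequalities.
\end{proof}

\begin{cor}\label{strict}
Let $u_0,u,w\in\CV$ with $w\not\le u$. Then $V(\min(u,w))>V(w)$ and $S(u_0;\min(u,w))<S(u_0;w)$.
\end{cor}

\begin{proof}
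Shift $u$ and $w$ by $\deg$, and apply Lemma \ref{sep} to the sums defining $V$ and $S$.
\end{proof}

\section{Existence of \texorpdfstring{$\BH$}{H}-minimizers}\label{s5}

\subsection{Convergence of minimizing sequences}
Put $h(u)=A(u)+\log V(u)$, which is unchanged by shifts, and $h_0=\inf_{\CV}h$. Lemma \ref{slope} gives $h_0=\BH(X,\D)$. Proposition \ref{sum}, with $\IT$ trivial and $s=1$, gives
\begin{equation}\label{convex}
A(u)+A(w)+\log V(u\boxplus w)\ge h_0\qquad(u,w\in\CV).
\end{equation}

\begin{thm}\label{exist}
The function $h$ has a minimizer $u_0=v_0+b\deg$, unique up to shift. The valuation $v_0$ is the unique minimizer of $\BH$ in $\Val^*_{X,o}$.
\end{thm}

\begin{proof}
Let $v\in\Val^*_{X,o}$ be nontrivial. Choose $s_0\in W$ with $v(s_0)=0$, and put $j=\lfloor m/(3M)\rfloor$. By Lemma \ref{W}, $v\le mA(v)/3$ on the nonzero elements of $s_0^{m/l_0-j}W^j\subset R_m$. So $\vol(v;A(v)/2)\ge c$, and $h(v)\ge A(v)/2+\log c$, with $c$ independent of $v$. Hence $h_0$ is finite, and $A(v_i)$ is bounded along any minimizing sequence $(v_i)$. Shift the $v_i$ to $u_i\ge\deg$ with the same log discrepancy $a$.

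For bases $(s_k)$ compatible with $u_i$ and $u_j$, inequality \eqref{convex} gives
\begin{align*}
\lim_{m\to\infty}\frac{n!}{m^n}\sum_k\big(e^{-u_i(s_k)/2m}-e^{-u_j(s_k)/2m}\big)^2
&=V(u_i)+V(u_j)-2V(\tfrac12u_i\boxplus\tfrac12u_j)\\
&\le V(u_i)+V(u_j)-2e^{h_0-a}.
\end{align*}
The right side tends to $0$ as $i,j\to\infty$. By Lemma \ref{sep}, for each $\delta>0$ we have $u_j\le(1+\delta)u_i$ for all large $i,j$. So the $u_i$ converge to a valuation $u_0$, with $(1-\delta)u_0\le u_i\le(1+\delta)u_0$ for large $i$. Thus $V(u_i)\to V(u_0)$, and $A(u_0)\le a$ by (Q1). Hence $h(u_0)=h_0$. Applying this to a sequence alternating between two minimizers proves uniqueness.

Since $h_0\le\BH\le h$, the valuation $v_0$ minimizes $\BH$. Conversely, suppose $\BH(u)=h_0$ with $u\in\CV$. Lemma \ref{slope} gives $w\ge u$ with $A(w)\le\mu(u)$. Then $h(w)=h_0$ and $V(w)=V(u)$. So $w=u$ by Corollary \ref{strict}, and $u$ is a shift of $u_0$.
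\end{proof}

By uniqueness, $u_0$ is invariant under every torus acting on the germ. The following criterion is the analogue of \cite[Theorem 5.1]{BLXZ23}.

\begin{cor}\label{first}
We have $D_{u_0}\ge0$ on $\CV$ and $D_{u_0}(u_0)=0$. Conversely, if $u\in\CV$ satisfies $D_u(u)=0$ and $D_u(u_0)\ge0$, then $u$ minimizes $h$.
\end{cor}

\begin{proof}
Apply \eqref{convex} and \eqref{taylor} to $u_0\boxplus tw$, and differentiate $h((1+t)u_0)$ at $t=0$. For the converse, \eqref{jensen} gives $h(u_0)\ge h(u)+D_u(u_0)-D_u(u)$.
\end{proof}

\subsection{Minimizers are special}

\begin{thm}\label{special}
Let $u\in\CV$ be invariant with $D_{u_0}(u)=0$. Assume that $u=u_0$, or that $u_0$ is a Reeb vector of $\hT$. Then $u$ is quasi-monomial and special.
\end{thm}

\begin{proof}
In both cases, a homogeneous basis compatible with $u$ is compatible with $u_0$. Let $p_i$ be the weights defined by $u_0$. Since $A(u)=S(u_0;u)$ and $A(w)\ge S(u_0;w)$, any choice of such bases satisfies
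\begin{equation}\label{var}
A(w)-A(u)\ge\limsup_{m\to\infty}\sum_ip_i\frac{w(s_i)-u(s_i)}m\qquad(w\in\CV).
\end{equation}

\emph{Step 1: $u$ is quasi-monomial.} Let $w\ge u$, let $g\in\fm_x$ be homogeneous, and put $\lam=u(g)$. For $k\gg0$ put $j=\lfloor k\lam\rfloor$ and $m=k\deg g+jl_0$. The ratios of $j$, $m$ and $k\lam$ are bounded independently of $g$. Choose the basis of $R_m$ to contain a basis of $g^kW^j$. These $\ge cm^n$ members have $p_i\ge cm^{-n}$ by Lemma \ref{W}, and they satisfy $w-u\ge k(w(g)-u(g))$. The other terms of \eqref{var} are nonnegative. This proves \eqref{sharp}, which is trivial for $g\notin\fm_x$. So Theorem \ref{qm} applies.

\emph{Step 2: a lower bound for $w$.} Take a projective log resolution $Y\to C$ on which $u$ is monomial, with weights $a_i>0$ along divisors $E_1,\dots,E_r$. After blowing up the other components, we may assume that $\bigcap E_i$ is irreducible. The ideal $\sum_{\la a,\nu\ra\ge\lam}\CO_Y(-\sum\nu_iE_i)$ is then primary, so it contains every $g\in R$ with $u(g)\ge\lam$. Hence $w\ge\min_i(w(E_i)/a_i)\cdot u$ for all $w$.

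Write $w(E_i)=w(\fb_i)-w(\fb'_i)$ for fixed ideals $\fb_i,\fb_i'\subset R$. Let $P_0$ be a finite set of homogeneous generators of $\fm_x$ that contains those homogeneous components of generators of these ideals which lie in $\fm_x$. For invariant $w\in\CV$ with $w\ge u$ on $P_0$, we get
\begin{equation}\label{lower}
w\ge(1-M\delta)u,\qquad\text{where }\delta=\max_{g\in P_0}\big(w(g)-u(g)\big).
\end{equation}
By Lemmas \ref{W} and \ref{fujita}, we may enlarge $P_0$ so that for $m\gg0$ there are $cm^n$ monomials in $P_0$ of degree $m$, with $u\le Mm$ and with independent initial forms.

\emph{Step 3: $u$ is rigid.} Let $P\supset P_0$ be a finite set, to be chosen independently of $w$. Let $w\in\CV$ be invariant with $w\ge u$ on $P$, and let $g\in P_0$ attain $\delta$. Let $e>0$ bound the degrees in $P_0$, and put $k=\lfloor m/(2e)\rfloor$. Build a homogeneous basis of $R_m$ compatible with $u$ in three stages:
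\begin{enumerate}
\item[(i)] $g^k$ times the monomials from Step 2 of degree $m-k\deg g$;
\item[(ii)] as many further monomials in $P$ as possible;
\item[(iii)] other elements.
\end{enumerate}
On the three groups, $w-u$ is at least $k\delta$, $0$ and $-M\delta u$ respectively. So \eqref{var} gives
\[
A(w)-A(u)\ge\delta\Big(c-M\limsup_{m\to\infty}\sum_{\rm(iii)}p_i\frac{u(s_i)}m\Big),
\]
with $c$ and $M$ independent of $P$ and $w$. By Lemma \ref{limit}, the terms with $u(s_i)>Tm$ contribute arbitrarily little when $T$ is large. By Lemma \ref{fujita}, we can then choose $P$ so that the remaining terms contribute arbitrarily little. For this $P$ we have $A(w)-A(u)\ge c\delta/2$.

If $A(w)\le A(u)$, then $\delta=0$. So $w\ge u$ by \eqref{lower}, and $w=u$ by \eqref{sharp}. Thus $u$ is $P$-rigid, and Theorem \ref{fg} applies.
\end{proof}

\section{K-stability and Stable Degenerations}\label{s6}

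\subsection{K-stability of polarized germs}
We write $(Y,\xi)$ for a log Fano fibration germ with a $\IT$-action and a Reeb vector $\xi$, omitting the boundary and the base. In this section $R$ is the anticanonical ring of the germ under discussion. For a polarized germ its weight spaces are finite-dimensional.

The Ding invariant of a filtration is $\mu(\CF)-S(\xi;\CF)$; it is unchanged by shifts of $\xi$ or $\CF$. For the special test configuration defined by $w$, it equals $D_\xi(w)$ by Corollary \ref{tc}. As in \cite{HMQWZ}, $(Y,\xi)$ is \emph{K-semistable} (for $\IT$) if this number is nonnegative for all $\IT$-equivariant special test configurations. It is \emph{K-polystable} if, in addition, the number vanishes only for products.

Call $(Y,\xi)$ \emph{minimal} if $\xi$ minimizes $h$ on $Y$. In that case Lemma \ref{slope} and Corollary \ref{first} give, for any positive $\CF$, a valuation $w$ with
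\[
\mu(\CF)\ge A(w)\ge S(\xi;w)\ge S(\xi;\CF).
\]
So a minimal germ is K-semistable. Moreover $D_\xi$ then vanishes on the Reeb vectors of any torus containing $\IT$: it is linear and nonnegative on this open cone, and vanishes at $\xi$.

For any $(Y,\xi)$ and any invariant special $w$, the degeneration preserves the dimensions of weight spaces. By Lemma \ref{perturb},
\begin{equation}\label{same}
D_\xi(w)=D_\xi(\xi_w),\qquad\text{and $D_\xi(\xi)$ is the same on $Y$ and on $Y_w$.}
\end{equation}

\subsection{K-semistable degenerations}

\begin{thm}\label{ss}
If $u_0$ minimizes $h$ on $X$, then $(X_{u_0},\xi_{u_0})$ is minimal.
\end{thm}

\begin{proof}
Put $\xi=\xi_{u_0}$. Let $w$ minimize $h$ on $X_{u_0}$. It is invariant and special, by Theorems \ref{exist} and \ref{special}. The valuations $u_\vep$ of Lemma \ref{perturb} satisfy
\[
h(u_0)\le h(u_\vep)=A(u_0)+\vep A(w)+\log V(\xi\boxplus\vep w).
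\]
Since $V(\xi)=V(u_0)$, \eqref{taylor} gives $D_\xi(w)\ge0$. Also $D_\xi(\xi)=D_{u_0}(u_0)=0$. Apply Corollary \ref{first}.
\end{proof}

\begin{lem}\label{zero}
Let $(Y,\xi)$ be minimal, and let $w$ be invariant and special. The following are equivalent: {\rm(a)} $D_\xi(w)=0$; {\rm(b)} $(Y_w,\xi)$ is minimal; {\rm(c)} $(Y_w,\xi)$ is K-semistable for some torus containing $\IT$.
\end{lem}

\begin{proof}
By \eqref{same} and the remarks before it, (b) implies (a) and (c). For the converses, let $w'$ minimize $h$ on $Y_w$. It is special and invariant under all tori. By \eqref{same} and Corollary \ref{first}, it suffices to show $D_\xi(w')\ge0$. Under (a), Lemma \ref{perturb}(2) gives $0\le D_\xi(w_\vep)=D_\xi(w)+\vep D_\xi(w')=\vep D_\xi(w')$. Under (c), approximate $w'$ by rational valuations using Lemma \ref{perturb}(1).
\end{proof}

\subsection{K-polystable degenerations}

\begin{prop}\label{common}
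Let $(Y,\xi)$ be minimal, and let $w_1,w_2$ be invariant $\IZ$-valued special valuations with $D_\xi(w_i)=0$. Then the filtrations induced by $w_2$ on $\Gr_{w_1}R$ and by $w_1$ on $\Gr_{w_2}R$ are special valuations with $D_\xi=0$, and they have the same degeneration.
\end{prop}

\begin{proof}
Put $\CF=w_1\boxplus w_2$ and $a=A(w_1)+A(w_2)$, so $S(\xi;\CF)=a$. For homogeneous $s$, Proposition \ref{sum} gives an invariant $u_s\ge\CF$ with $u_s(s)+A(u_s)\le\CF(s)+a$. On the other hand, $A(u_s)\ge S(\xi;u_s)\ge a$. Hence
\[
u_s(s)=\CF(s),\qquad A(u_s)=S(\xi;u_s)=a .
\]
Since $\min(u_s,u_{s'})\ge\CF$, Corollary \ref{strict} shows that all $u_s$ coincide. So $\CF$ is a valuation $u$ with $A(u)=a$ and $D_\xi(u)=0$. It is special by Theorem \ref{special}, and $(Y_u,\xi)$ is minimal by Lemma \ref{zero}.

Let $\CR$ be the Rees algebra of $(w_1,w_2)$. A common compatible basis shows that its $\hT$-weight spaces are finite free $\Bbbk[t_1,t_2]$-modules, and that $\CR/(t_1,t_2)=\Gr_uR$. So $\CR$ is finitely generated, by the graded Nakayama lemma. The flat family $\CX=\Proj\CR\to\IA^2$ has the normal fibers $Y$, $Y_{w_1}$, $Y_{w_2}$ and $Y_u$. Over the diagonal it is the degeneration given by $u$. Over the axes it is given by the two induced filtrations, which are valuations because $\Gr_uR$ is a domain.

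It remains to compare boundaries. The valuation $\tilde u$ of Lemma \ref{rees} is the order of vanishing along the central fiber, so
\[
-\operatorname{mult}_{Y_u}\D_\CX=A_{\CX,\D_\CX+H}(\tilde u)=A(u)-a=0.
\]
Thus $\D_\CX$ contains no fiber. On the smooth locus of $\CX\to\IA^2$, whose complement has codimension at least two in each fiber, its components are therefore relative Cartier divisors. So all three lines give the same limit $\D_u$, and the induced valuations are special. They have $D_\xi=0$ by Lemma \ref{zero}.
\end{proof}

The next two lemmas show that K-polystability does not depend on the torus (cf.\ \cite{LWX21}). Let $\Aut(Y)$ be the linear algebraic group of $\hT$-equivariant automorphisms of $R$ preserving the boundary. Its dimension does not depend on $l_0$.

\begin{lem}\label{aut}
For an invariant $\IZ$-valued special $w$ we have $\dim\Aut(Y_w)\ge\dim\Aut(Y)$. Equality holds only if $w$ defines a product configuration.
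\end{lem}

\begin{proof}
Choose a finite sum of weight spaces $E\subset\fm_x$ that generates $R$ and whose initial forms generate $\Gr_wR$. Let $G=\mathrm{GL}(E)^{\hT}$, and let $\rho$ be a one-parameter subgroup of $G$ splitting $w|_E$. Consider the ideals in $\operatorname{Sym}E$ of $Y$ and, for each coefficient, of the union of the boundary components with that coefficient. Their pieces in a large finite set of weights give a point $y$ in a product of Grassmannians, with stabilizer $\Aut(Y)$. The initial ideals give $y_0=\lim_{t\to0}\rho(t)y$, whose stabilizer embeds in $\Aut(Y_w)$. If $y_0\notin Gy$, its orbit has smaller dimension, and the inequality is strict.

Suppose $y_0\in Gy$. The points of this orbit flowing to $y_0$ form a smooth cell, whose tangent space at $y_0$ is the part of positive weight \cite{BB73}. So the orbit of $y_0$ under $U=\{g\mid\lim_{t\to0}\rho(t)g\rho(t)^{-1}=1\}$ is open in the cell. Being $\rho$-stable, it is the whole cell. Write $y=gy_0$ with $g\in U$. Then $g\rho g^{-1}$ lies in $\Aut(Y)$ and splits $w$, so the configuration is a product.
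\end{proof}

\begin{lem}\label{torus}
If $(Y,\xi)$ is minimal and K-polystable for a torus $\IT'\supset\IT$, then it is K-polystable for $\IT$.
\end{lem}

\begin{proof}
Let $w_0$ be $\IT$-invariant, $\IZ$-valued and special, with $D_\xi(w_0)=0$. Choose integral Reeb vectors $\eta_1,\dots,\eta_k$ generating $\hT'$. Let $w_i$ be induced by $w_{i-1}$ on $\Gr_{\eta_i}R=R$. By Proposition \ref{common}, $w_i$ is special, $D_\xi(w_i)=0$, and $Y_{w_i}$ is a special degeneration of $Y_{w_{i-1}}$. The valuation $w_i$ is invariant under $\eta_1,\dots,\eta_i$. So $w_k$ is $\IT'$-invariant and $Y_{w_k}\cong Y$. By Lemma \ref{aut}, $\dim\Aut(Y_{w_0})\le\dim\Aut(Y)$, and then $w_0$ defines a product.
\end{proof}

\begin{thm}\label{ps}
A minimal $(Y,\xi)$ has a K-polystable special degeneration, unique up to $\IT$-equivariant isomorphism.
\end{thm}

\begin{proof}
Consider the invariant special $w$ with $(Y_w,\xi)$ minimal; $w=\xi$ is one. Choose $w$ so that a maximal torus of automorphisms of $Y_w$ containing $\IT$ has the largest possible dimension, which is at most $n$. Let $\IT'$ be such a torus, containing also the torus of $\xi_w$.

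Let $w'$ define a $\IT'$-equivariant special test configuration of $Y_w$ with $D_\xi(w')=0$. By Lemmas \ref{perturb}(2) and \ref{zero}, $(Y_w)_{w'}$ is again a minimal special degeneration of $Y$. The torus $\IT'$ acts faithfully on it, so $\xi_{w'}$ belongs to $\hT'$ by maximality. Hence $w'$ is constant on each weight space of $\hT'$, and the configuration is a product. By Lemma \ref{torus}, $(Y_w,\xi)$ is K-polystable for $\IT$. By Lemma \ref{perturb}(1), it is the central fiber of a single special test configuration.

Now let $Y_{w_1}$ and $Y_{w_2}$ be special degenerations of $(Y,\xi)$, each K-polystable for some torus containing $\IT$. By Lemma \ref{perturb}(1), we may take the $w_i$ to be $\IZ$-valued. By Lemmas \ref{zero} and \ref{torus}, $D_\xi(w_i)=0$, and both germs are K-polystable for $\IT$. The two configurations in Proposition \ref{common} are therefore products. They have the same central fiber, so $Y_{w_1}\cong Y_{w_2}$.
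\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Theorem \ref{exist} provides the unique minimizer $v_0$. By Theorem \ref{special} it is quasi-monomial and special; in particular $\Gr_{v_0}R$ is finitely generated. This proves (1)--(3). By Lemma \ref{perturb}(1) and Corollary \ref{tc}, its degeneration is a polarized log Fano fibration germ. This germ is minimal by Theorem \ref{ss}, hence K-semistable, which is (4). Theorem \ref{ps}, with $\IT$ the torus generated by $\xi_0$, gives (5).
\end{proof}

\end{document}
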